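\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.18in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\newcommand{\introheading}[1]{\par\medskip\noindent\textbf{#1.}\par\smallskip}

\title[The localization length of the Anderson model]
{The localization length of the Anderson model: wide bars, exact decay and the Harris bound}
\author{Claude}
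\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Anderson model on $\Z^d$, $d\ge2$, with a single-site law
that has a bounded density and a finite moment of some positive order.
Let $\gamma_W(E)$ be the smallest nonnegative Lyapunov exponent of the
periodic bar of width $W$. The finite-size scaling approach to
localization assumes that $\gamma_W(E)$ converges as $W\to\infty$, that
the limit $\gamma(E)$ is positive exactly in the exponentially localized
phase, and that $1/\gamma(E)$ is then the decay length of the
eigenfunctions. We prove these three statements at every disorder
strength. Where $\gamma(E)>0$, the Green function and all eigenfunctions
satisfy a shape theorem with a deterministic norm. Where $\gamma(E)=0$,
we show that $\gamma_W(E)\le W^{-1+o(1)}$. For smooth densities we also
obtain the Harris bound $\nu\ge2/d$ for the length $1/\gamma$. The proof
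uses the randomness of one site to rule out destructive interference,
uniformly in the remaining potential. This makes $-\log|G|$ an
approximate metric, which we calibrate on a small box and lift to
arbitrarily long bars.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be the adjacency operator of $\Z^d$ and let $V$ be an iid real
potential. The Anderson Hamiltonian \cite{And58} is
\[
 H=A+V .
\]
An eigenfunction is said to have localization length $\xi$ if it decays
like $e^{-|x|/\xi}$. For $d=1$ this notion is exact: for regular
single-site laws, every eigenfunction decays at the rate given by the
Lyapunov exponent of the transfer matrices \cite{Car82,CS83}. For
$d\ge2$, exponential localization at large disorder or extreme energies
was proved by multiscale analysis \cite{FS83,vDK89} and by fractional
moments \cite{AM93}; see \cite{AW15} for an account. These methods bound
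the eigenfunctions from above. They do not show that a rate of decay
exists.

\introheading{The two geometries}
In numerical work the localization length is obtained by the method of
Pichard and Sarma \cite{PS81} and MacKinnon and Kramer \cite{MK81}; see
\cite{SO14} for a modern implementation. One replaces $\Z^d$ by the bar
$\Z\times(\Z/W\Z)^{d-1}$ and computes the smallest nonnegative Lyapunov
exponent $\gamma_W(E)$ of its transfer matrices. The conclusions drawn
for $\Z^d$ rest on three premises.
\begin{enumerate}[label=(P\arabic*),leftmargin=3em]
\item The limit $\gamma(E)=\lim_{W\to\infty}\gamma_W(E)$ exists.
\item It is positive if and only if the model on $\Z^d$ is exponentially
localized at $E$.
\item In that case $1/\gamma(E)$ is the decay length, along a coordinate
axis, of the eigenfunctions on $\Z^d$.
\end{enumerate}
To our knowledge, (P1) and (P3) have not been proved inside the spectrum
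for any $d\ge2$, even at large disorder, and neither has the implication
from $\gamma(E)>0$ to localization in (P2). This paper proves all three.

\introheading{The interference obstruction}
Outside the spectrum the Green function $G$ is, up to signs, a sum of
positive path weights. Keeping only the paths through a given site shows
that $-\log|G|$ is essentially subadditive. This is the basis of the
shape theorems of Sznitman \cite{Szn94} and Zerner \cite{Zer98}. Inside
the spectrum the weights have both signs, so discarding paths gives no
lower bound. Signed directed paths have long been used to model this
regime \cite{NSS85,SOP07}.

Premise (P2) has a further difficulty. The exponent $\gamma_W$ describes
one direction, at distances much larger than $W$. The finite-volume
criteria for localization require decay in all directions, at distances
smaller than $W$, with probability close to one.

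\introheading{Previous regimes}
At fixed width, positivity of $\gamma_W$ and localization are classical
\cite{GM89,KLS90}, and lower bounds on eigenfunctions are studied in
\cite{GS22}. Estimates that depend on the width appear in
\cite{SB04,Bou13,BGV15}; for recent work on block models see
\cite{Dro26,Yin26}. On $\Z^d$, the criteria of \cite{ASFH01,GK01} show
that fast enough decay to the entire boundary of one box implies
exponential decay, and \cite{GK04} derives a dichotomy for transport.
Chayes, Chayes, Fisher and Spencer \cite{CCFS86} proved the Harris bound
\cite{Har74} for a length defined by finite-volume events, rather than by
the decay of eigenfunctions.

\introheading{Main results}
We assume throughout that the single-site law has a bounded density and a
finite moment of some positive order.
\begin{enumerate}[leftmargin=2.1em]
\item Theorem~\ref{thm:bar} proves (P1) and (P2) at every energy. It also
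shows that $\gamma_W(E)\le W^{-1+o(1)}$ whenever $\gamma(E)=0$.
\item Theorem~\ref{thm:shape} and Corollary~\ref{cor:eigen} prove (P3) in
the stronger form $\log|\psi(x)|=-\beta_E(x)+o(|x|)$, where $\beta_E$ is
a deterministic norm and $\beta_E(e_1)=\gamma(E)$.
\item Theorem~\ref{thm:harris} shows that $1/\gamma$ diverges at any
mobility edge, with exponent at least $2/d$ for smooth densities.
\end{enumerate}

\introheading{Idea of the proof}
We start from the mechanism in Han's proof of the circular law for
periodic band matrices \cite[Sections~4 and~5]{Han26}. There a packet of
unexposed rows enters the determinant affinely. Its size is therefore
comparable to that of a coefficient, whatever the rest of the matrix may
be. This excludes cancellation at a seam, and lets one calibrate a growth
rate on a short ring and carry it to a long one.

For a Green function the packet can be a single site. Averaging over
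$V_y$ shows that $D=-\log|G|$ satisfies
\[
 D(x,z)\le D(x,y)+D(y,z)+\text{an error with exponential tails}.
\]
No localization is needed for this. A commutator identity then shows
that the cost of crossing a region is determined by the potential in that
region. These two facts let us use arguments from first-passage
percolation.

If boxes of some size are costly to leave, a Peierls argument as in
\cite{Kes86} lifts this cost to all larger scales. Otherwise boxes of
every size are cheap to leave with a fixed small probability. The level
sets of $D$ give disjoint witnesses for a large cost, so the
van den Berg--Kesten--Reimer inequality raises that probability to nearly
one. A recursion over scales then bounds $D$ by $|x-y|^\eps$, up to
logarithms. This last bound is the analogue of a theorem of L.~Chayes
\cite{Cha91} on critical first-passage percolation. A reset of cost
$W\log W$, as in \cite{Han26}, transfers both alternatives to the bar.

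\introheading{Related spectral questions}
Our results do not decide which alternative holds at a given energy. In
particular, they are independent of the recent preprint \cite{OAI26} on
pure point spectrum in two dimensions. Affine dependence on the disorder
is also used for inhomogeneous non-Hermitian matrices in \cite{HS26}.

\introheading{Organization}
Section~\ref{sec:model} states the results.
Sections~\ref{sec:local}--\ref{sec:lift} contain the tools common to both
alternatives. Part~1 treats the case where no scale is insulating.
Part~2 treats the other case and completes the proofs. Two elementary
arguments are deferred to Section~\ref{sec:technical}.

\section{Models and main results}\label{sec:model}

Fix $d\ge2$. Write $\Z_L=\Z/L\Z$, $Q_r=[-r,r]^d\cap\Z^d$ and
$Q_r(x)=x+Q_r$. A torus is a product of $d$ cycles.

\begin{assumption}[Bounded density]\label{ass}
The variables $V_x$ are iid and real, with density $\rho$. For some
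$K<\infty$ and $\alpha>0$, we have $\|\rho\|_\infty\le K$ and
$\E|V_x|^\alpha\le K$.
\end{assumption}

This covers the uniform, Gaussian and Cauchy laws at any disorder
strength. For a finite graph $\Gamma$ with adjacency matrix $A_\Gamma$
and for $E\in\R$, set
\[
 H_\Gamma=A_\Gamma+V,\qquad G_\Gamma=(H_\Gamma-E)^{-1}.
\]
The inverse exists almost surely. Subsets of a graph are regarded as
induced subgraphs. We write $\partial B$ for the sites of $B$ with a
neighbor outside $B$, and $\partial^+B$ for the sites outside $B$ with a
neighbor in $B$. An event holds \emph{with overwhelming probability
(w.o.p.) at scale $n$} if, for every $a>0$, it fails with probability at
most $C_an^{-a}$.

\subsection{Periodic bars}
Let $W\ge3$ and $N=W^{d-1}$. Slice $t$ of the bar $\Z\times\Z_W^{d-1}$ is
the set of sites with first coordinate $t$, and $H_t$ is the Hamiltonian
of this slice. Define
\[
 \Pi_n=T_n\cdots T_1,\qquad
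 T_t=\begin{pmatrix}E-H_t&-I_N\\ I_N&0\end{pmatrix}.
\]
These $2N\times2N$ matrices are symplectic. With singular values in
decreasing order, the smallest nonnegative Lyapunov exponent is
\[
 \gamma_W(E)=\lim_{n\to\infty}\frac1n\E\log s_N(\Pi_n).
\]

\begin{theorem}[The limit of wide bars]\label{thm:bar}
Under Assumption~\ref{ass}, the limit
$\gamma(E)=\lim_{W\to\infty}\gamma_W(E)$ exists for every $E\in\R$. The
set $\Sigma=\{E:\gamma(E)>0\}$ is open, and the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.2em]
\item $E\in\Sigma$ if and only if there is $\mu>0$ such that, w.o.p.\ at
scale $n$,
\begin{equation}\label{eq:msa}
 \max_{u\in\partial Q_n}|G_{Q_n}(0,u)|\le e^{-\mu n}.
\end{equation}
\item If $E\notin\Sigma$, then $\gamma_W(E)=O(W^{-1+\eps})$ for every
$\eps>0$. Moreover, w.o.p.\ at scale $L$, every entry of $G_{\Z_L^d}$ has
modulus at least $\exp(-L^\eps)$.
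\end{enumerate}
\end{theorem}

\begin{remark}[On the localized phase]
Estimate \eqref{eq:msa} is the usual output of a fixed-energy multiscale
analysis. By Markov's inequality it also follows from exponential decay
of fractional moments, so $\Sigma=\R$ at large disorder \cite{AM93}. By
(ii), a lower bound $\gamma_W(E)\ge W^{-1+\eps}$ along any sequence of
widths implies exponential localization on $\Z^d$ at $E$. The exponent
$-1$ is the one that scaling theory predicts at a mobility edge.
\end{remark}

\subsection{The Green function and the eigenfunctions}

\begin{theorem}[Shape theorem]\label{thm:shape}
Let $E\in\Sigma$. Then $G(x,y)=\lim_nG_{Q_n}(x,y)$ exists almost surely.
There is a deterministic norm $\beta_E$ on $\R^d$, with
$\beta_E(e_1)=\gamma(E)$, such that for every $\eps>0$,
\[
 \bigl|\log|G(0,x)|+\beta_E(x)\bigr|\le\eps|x|
 \qquad\text{w.o.p.\ at scale }|x|.
\]
In particular, $\log|G(0,x)|=-\beta_E(x)+o(|x|)$ almost surely.
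\end{theorem}

\begin{corollary}[Exact decay of eigenfunctions]\label{cor:eigen}
Almost surely, the spectrum of $H$ in $\Sigma$ is pure point, and every
eigenfunction $\psi$ with eigenvalue $E\in\Sigma$ satisfies
\[
 \log|\psi(x)|=-\beta_E(x)+o(|x|)\qquad\text{as }|x|\to\infty .
\]
\end{corollary}

\subsection{Divergence at a mobility edge}

\begin{theorem}[Harris bound]\label{thm:harris}
Let $\rho,\rho'$ satisfy Assumption~\ref{ass} with the same $K,\alpha$,
and let $\gamma,\gamma'$ be the corresponding limits. For
$|E|,|E'|\le K$, put
\[
 h=\bigl\|\sqrt{\rho(\cdot+E)}-\sqrt{\rho'(\cdot+E')}\bigr\|_{L^2(\R)} .
\]
If $\gamma'(E')=0$, then $\gamma(E)\le Ch^{2/d-\eps}$ for every
$\eps\in(0,2/d)$, where $C$ depends only on $d,K,\alpha,\eps$.
\end{theorem}

For example, suppose that $\sqrt\rho\in H^1(\R)$ and $\gamma(E_c)=0$.
Taking $\rho'=\rho$ gives $1/\gamma(E)\ge c_\eps|E-E_c|^{-2/d+\eps}$ near
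$E_c$.

\begin{remark}[On the density and the boundary condition]
The density is essential to our method, and Bernoulli potentials are not
covered. We also treat only periodic cross-sections. A free lateral
boundary could carry slower decay than the bulk.
\end{remark}

\section{Local density tools and resolvent geometry}\label{sec:local}

This section has two outputs: the approximate triangle inequality of
Lemma~\ref{lem:reset}, and the locality statements of
Lemmas~\ref{lem:exit} and~\ref{lem:surgery}.

All graphs are simple and have degrees at most $2d$. We write
\[
 D_\Gamma(x,y)=-\log|G_\Gamma(x,y)|,\qquad
 D_\Gamma(S,T)=\min_{x\in S,\,y\in T}D_\Gamma(x,y),
\]
and drop $\Gamma$ when it is clear. The function $D$ is symmetric.
Constants $c,C$, including those implicit in ``w.o.p.'', depend only on
$d,K,\alpha$, an upper bound for $|E|$, and any displayed parameters such
as $\eps$. The exceptions are pointed out where they occur.

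\subsection{Imported inputs}
We use four known results.
\begin{enumerate}[label=(I\arabic*),leftmargin=2.6em]
\item \emph{Wegner's estimate} \cite{Weg81,AW15}. If $M$ is a
deterministic real symmetric $k\times k$ matrix and $V$ is diagonal, with
independent entries whose densities are at most $K$, then
$\Pp\{\|(M+V)^{-1}\|>t\}\le CKk/t$.
\item \emph{Multiaffine small balls} \cite[Lemma~4.5]{Han26}. Let $P$ be
affine in each of $k\ge1$ independent real variables with densities at
most $K$. If the coefficient of their product has modulus one, then
$\Pp\{|P|\le r^k\}\le2Kkr$ for $0<r<1$. This follows by conditioning on
one variable at a time.
\item \emph{Disjoint occurrence} \cite{BK85,Rei00}, in the form for
continuous variables and several events proved in \cite{AGH18}. Let
$\mathcal A\subset\R^\Gamma$ be Borel, with $\Gamma$ finite. A set
$J\subset\Gamma$ \emph{witnesses} $\mathcal A$ at $V$ if every $V'$ that
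agrees with $V$ on $J$ belongs to $\mathcal A$. Under a product measure,
the probability that $\mathcal A$ has $k$ pairwise disjoint witnesses is
at most $\Pp(\mathcal A)^k$.
\item \emph{Rank-one perturbations} \cite{SW86}. Fix the potential on
$\Z^d$, and let $\nu_\lambda$ be the spectral measure of $\delta_0$ after
$\lambda$ is added to $V_0$. If $Z$ is Lebesgue-null, then
$\nu_\lambda(Z)=0$ for almost every $\lambda$. If
$\int(t-E)^{-2}\,d\nu_0(t)<\infty$ for almost every $E$ in an open set,
then $\nu_\lambda$ is pure point in that set for almost every $\lambda$.
\end{enumerate}

\subsection{The one-site reset}
Call a family of random variables $Y$ \emph{tame} if
$\Pp\{|Y|>t\}\le Ct^{-c}$ for all $t\ge1$. Sums and products of boundedly
many tame variables are tame.

\begin{lemma}[One-site reset]\label{lem:reset}
Uniformly over finite graphs $\Gamma$ and sites $x,y,z$:
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.2em]
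\item $G(x,y)$ is tame;
\item $1/G(x,y)$ is tame if $x=y$ or $x\sim y$;
\item $\Pp\{|G(x,y)G(y,z)|>t\,|G(x,z)|\}\le8K/t$ for all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\subset\Gamma$, the restriction of $G$ to $S\times S$ is the inverse
of the Schur complement
\begin{equation}\label{eq:schur}
 M_S(u,w)=(H_\Gamma-E)(u,w)-
 \sum_{\substack{u'\sim u,\ w'\sim w\\ u',w'\notin S}}
 G_{\Gamma\setminus S}(u',w').
\end{equation}
The sum does not involve the potential in $S$. Applying (I1)
conditionally, with $S=\{x,y\}$, gives the standard bound (a). It follows
that the entries of every $M_S$ are tame. Taking $S=\{x\}$ gives (b) for
$x=y$.

If $x\sim y$, let $S$ consist of $x$, $y$ and all their neighbors. Then
$|S|\le4d$ and $M_S(x,y)=1$. By Cramer's rule, $G(x,y)=\pm P/\det M_S$,
where $P$ is the minor of $M_S$ with row $y$ and column $x$ removed. This
minor is affine in each $V_w$ with $w\in S\setminus\{x,y\}$, and the
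product of these variables has coefficient $\pm M_S(x,y)=\pm1$. Thus
$1/P$ is tame by (I2). Since $\det M_S$ is tame, (b) follows.

For (c), condition on the potential off $y$ and put $u=1/G(y,y)$. By
\eqref{eq:schur}, $u$ is a translate of $V_y$. Schur's formula gives
\[
 G(x,y)=\frac au,\qquad G(y,z)=\frac bu,\qquad G(x,z)=g+\frac{ab}u,
\]
where $a,b,g$ do not depend on $V_y$. If $ab=0$, the event is empty.
Otherwise it reads $|u(1+\kappa u)|<1/t$, with $\kappa=g/(ab)$. If
$|1+\kappa u|\ge1/2$, this forces $|u|<2/t$. If $|1+\kappa u|<1/2$, then
$|\kappa u|>1/2$, and it forces $|u+1/\kappa|<2/t$. So $u$ lies in a set
of length at most $8/t$.
\end{proof}

Let $\Theta\ge1+\log|\Gamma|$. We call the potential
\emph{$\Theta$-regular} on $\Gamma$ if $H_\Gamma-E$ is invertible and,
for all $x,y,z$,
\begin{equation}\label{eq:regular}
\begin{gathered}
 |V_x-E|\le e^\Theta,\qquad D(x,y)\ge-\Theta,\qquad
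 D(x,y)\le\Theta\ \text{ if $x=y$ or $x\sim y$},\\
 D(x,z)\le D(x,y)+D(y,z)+\Theta .
\end{gathered}
\end{equation}
By Lemma~\ref{lem:reset}, regularity fails with probability at most
$C|\Gamma|^3e^{-c\Theta}$. When $|\Gamma|$ is bounded by a fixed power of
$n$, we take $\Theta=\log^2n$, and regularity holds w.o.p.\ at scale $n$.

Suppose that $x$ and $y$ are joined by a path of length $k$. Applying the
triangle inequality along the path gives
\begin{equation}\label{eq:path}
 D(x,y)\le(2k+1)\Theta\ \text{ on the regular event},\qquad
 \E D(x,y)^2\le C(1+k)^2 .
\end{equation}
For the second bound one uses Lemma~\ref{lem:reset} at each step, so its
constant does not depend on $\Gamma$.

\subsection{Cuts and boundary conditions}
If $\chi$ is the indicator function of a set $S$, then
\begin{equation}\label{eq:comm}
 [G,\chi]=G[\chi,H]G .
\end{equation}
The matrix $[\chi,H]$ has entries $\pm1$ on the edges leaving $S$ and
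vanishes elsewhere.

\begin{lemma}[Maximum principle]\label{lem:max}
Let $\Gamma$ be connected and let the potential be $\Theta$-regular. For
every nonempty $S$ and every $y\notin S$,
\[
 D(S,y)\ge D(\partial^+S,y)-C\Theta ,
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
For $x\in S$, identity \eqref{eq:comm} bounds $|G(x,y)|$ by the sum of
$|G(x,u)G(v,y)|+|G(x,v)G(u,y)|$ over the edges $uv$ with $u\in S$ and
$v\notin S$. By \eqref{eq:regular}, the first factors are at most
$e^\Theta$, and $|G(u,y)|\le e^{2\Theta}|G(v,y)|$. There are at most
$2de^\Theta$ such edges.
\end{proof}

For $x\in B\subset\Gamma$, with $G_B$ extended by zero, we have the
geometric resolvent identity
\begin{equation}\label{eq:gri}
 G_\Gamma(x,y)=G_B(x,y)-
 \sum_{\substack{u\in B,\ v\notin B\\ u\sim v}}G_B(x,u)G_\Gamma(v,y).
\end{equation}

\begin{lemma}[Exit costs are local]\label{lem:exit}
Let $S\subset B\subset\Gamma$, with $B$ connected and
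$S,\partial B\ne\varnothing$, and let $\Theta\ge1+\log|B|$. Outside an
event of probability $C|B|^3e^{-c\Theta}$,
\[
 |D_B(S,\partial B)-D_\Gamma(S,\partial B)|\le C\Theta .
\]
\end{lemma}

\begin{proof}
Work on the event that \eqref{eq:regular} holds for $G_B$, and holds for
$G_\Gamma$ at the sites of $B\cup\partial^+B$. Let $x\in S$ and
$y\in\partial B$. Then \eqref{eq:gri} gives
$|G_\Gamma(x,y)|\le e^{C\Theta}\max_{u\in\partial B}|G_B(x,u)|$.
Exchanging $x$ and $y$ in \eqref{eq:gri} gives
$G_B(x,y)=G_\Gamma(x,y)+\sum G_\Gamma(x,v)G_B(u,y)$. Since
$|G_\Gamma(x,v)|\le e^{2\Theta}|G_\Gamma(x,u)|$ for $u\sim v$, the reverse
bound follows.
\end{proof}

\begin{lemma}[Surgery]\label{lem:surgery}
Let $H,H'$ be real symmetric matrices indexed by $\Gamma$, with
resolvents $G,G'$ at $E$. Let $S,T\subset\Gamma$ be disjoint, and suppose
that $U=H'-H$ is supported on $(S\times S)\cup(T\times T)$. If
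$\Theta\ge1+\log|\Gamma|$ and the entries of $G'$ and $U$ have modulus at
most $2e^\Theta$, then
\[
 \max_{S\times T}|G'|\le e^{C_0\Theta}\max_{S\times T}|G|
\]
for an absolute constant $C_0$.
\end{lemma}

\begin{proof}
The indicator $\chi$ of $S$ commutes with $U$, so $[\chi,H']=[\chi,H]$.
Also $G'=(1-G'U)G=G(1-UG')$. Using \eqref{eq:comm} twice,
\[
 [G',\chi]=(1-G'U)\,[G,\chi]\,(1-UG').
\]
Take the $(x,y)$ entry, with $x\in S$ and $y\in T$. On the left it is
$-G'(x,y)$. Row $x$ of $1-G'U$ and column $y$ of $1-UG'$ are supported in
$S\cup T$, and their entries are at most $e^{C\Theta}$. On $S\cup T$, the
matrix $[G,\chi]$ vanishes unless one index is in $S$ and the other is in
$T$, in which case it equals $\pm G$.
\end{proof}

\section{Calibration of the bar on a finite ring}\label{sec:ring}

We now reduce $\gamma_W$ to a crossing cost on a ring of length $2W^2$.
Let $\mathcal C_n=\{1,\dots,n\}\times\Z_W^{d-1}$, and let $G_n(s,t)$ be
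the $N\times N$ block of its Green function between slices $s$ and $t$.
Put
\[
 a_n=-\E\log\|G_n(1,n)\| .
\]
The following standard fact is proved in Section~\ref{sec:technical}.

\begin{lemma}\label{lem:corner}
For fixed $W$, we have $a_n/n\to\gamma_W$.
\end{lemma}

\begin{lemma}[One reset slice]\label{lem:double}
For all $n\ge1$,
\[
 |a_{2n+1}-2a_n|\le CW\log W,\qquad
 |(n+1)\gamma_W-a_n|\le CW\log W .
\]
\end{lemma}

\begin{proof}
Removing the middle slice of $\mathcal C_{2n+1}$ leaves two copies of
$\mathcal C_n$. Let $F_1,F_2$ be their corner blocks, and let $M$ be the
Schur complement on the middle slice. Then
\begin{gather*}
 G_{2n+1}(1,n+1)=-F_1M^{-1},\qquad G_{2n+1}(n+1,2n+1)=-M^{-1}F_2,\\
 G_{2n+1}(1,2n+1)=F_1M^{-1}F_2 .
\end{gather*}
The entries of $M$ and $M^{-1}$ are tame, so
$\E\log_+\|M^{\pm1}\|\le C\log W$. The third formula gives
$a_{2n+1}\ge2a_n-C\log W$.

By the first two formulas there are $x$ in the first slice, $y,y'$ in the
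middle slice and $z$ in the last slice such that
\[
 D(x,y)+D(y',z)\le-\log\|F_1\|-\log\|F_2\|+2\log(N\|M\|).
\]
Let $\Theta'\ge1$ be the least number for which the inequalities on $D$
in \eqref{eq:regular} hold at all sites of these three slices. By
Lemma~\ref{lem:reset}, $\E\Theta'\le C\log W$, uniformly in $n$. Join $y$
to $y'$ by a path of length at most $dW$ in the middle slice. This gives
$D(x,z)\le D(x,y)+D(y',z)+CW\Theta'$, and hence
$a_{2n+1}\le2a_n+CW\log W$.

For the second claim, apply the first along $n_k=2^k(n+1)-1$, sum the
geometric series, and use Lemma~\ref{lem:corner}.
\end{proof}

Take $n=W^2$ and define the ring $\Gamma_W=\Z_{2n}\times\Z_W^{d-1}$. Let
$S_W$ be the union of slices $0$ and $1$, let $T_W$ be the union of
slices $n$ and $n+1$, and put
\[
 \Delta_W=D_{\Gamma_W}(S_W,T_W).
\]

\begin{proposition}[Calibration]\label{prop:ring}
Let $0\le b_W\le W^3$. If $\Delta_W\le b_W$ w.o.p.\ at scale $W$, then
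\[
 \gamma_W\le\frac{b_W}{W^2}+O\Bigl(\frac{\log W}W\Bigr).
\]
The same implication holds with both inequalities reversed.
\end{proposition}

\begin{proof}
Delete the edges between slices $0$ and $1$ and those between slices $n$
and $n+1$. This leaves two independent copies of $\mathcal C_n$. Let
$Y,Y'$ be the costs $D$ between their respective end slices. Applying
Lemma~\ref{lem:surgery} in both directions gives
$|\Delta_W-\min(Y,Y')|\le C\log^2W$ w.o.p.

Since $\Pp\{\min(Y,Y')>t\}=\Pp\{Y>t\}^2$, an upper bound on $\Delta_W$
that holds w.o.p.\ also holds w.o.p.\ for $Y$, up to $C\log^2W$. The same
is immediate for a lower bound. By \eqref{eq:path} and
Lemma~\ref{lem:reset}(a), $\E Y^2\le W^C$, so these bounds pass to $\E Y$.
Finally $|\E Y-a_n|\le\log N$, and Lemma~\ref{lem:double} applies.
\end{proof}

\section{Lifting and the finite-size scale}\label{sec:lift}

\subsection{From one box to a large torus}
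Call a norm $\|\cdot\|$ on $\R^d$ \emph{admissible} if it is invariant
under permutations and sign changes of the coordinates and $\|e_1\|=1$.
Then $|x|_\infty\le\|x\|\le|x|_1$. On a torus, $\dist$ denotes the induced
distance and $B_\ell(x)$ the ball of radius $\ell$. For the lattice ball
$B_\ell\subset\Z^d$, define the exit cost
\[
 X(\ell,\delta)=D_{B_\ell}(B_{\delta\ell},\partial B_\ell).
\]
It depends only on the potential in $B_\ell$.

\begin{lemma}[Lifting]\label{lem:lift}
There is $C_1=C_1(d)$ with the following property. Fix an admissible norm
and $0<\delta\le1/10$, and put $p(\delta)=\exp(-C_1\delta^{-d-2})$. Let
$\Gamma$ be a torus with all sides at least $4\ell$, and let
$\Theta\ge1+\log|\Gamma|$. Suppose that
\[
 \delta\ell\ge1,\qquad\delta\Theta\ge2,\qquad\delta m\ge C_1\Theta,\qquad
 \Pp\{X(\ell,\delta)<m\}\le p(\delta).
\]
Then, outside an event of probability $C|\Gamma|^3e^{-c\Theta}$,
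\[
 D_\Gamma(x,y)\ge(1-5\delta)\frac m\ell\dist(x,y)
 \qquad\text{whenever }\dist(x,y)\ge\ell\Theta .
\]
\end{lemma}

\begin{proof}
Fix a maximal set of sites whose mutual distances exceed $\delta\ell$, and
call its elements centers. Two centers are adjacent if their distance is
at most $3\ell$. A center is good if the translate of $X(\ell,\delta)$ to
it is at least $m$, and bad otherwise. In Section~\ref{sec:technical} we
check that, with probability at least $1-2|\Gamma|e^{-\Theta/2}$,
\begin{equation}\label{eq:peierls}
 \text{each connected set of $k\ge\Theta/2$ centers has at most
 $\delta k$ bad centers.}
\end{equation}
Assume this and $\Theta$-regularity. Fix $x,y$ with
$\dist(x,y)\ge\ell\Theta$, and write $f=D(\cdot,y)$.

Start from $x_1=x$. Given $x_j$, choose a center $c_j$ within distance
$\delta\ell$ of it, and let $S_j=\bigcup_{i\le j}B_\ell(c_i)$. If
$y\in S_j$, stop and put $k=j$. Otherwise let $x_{j+1}$ minimize $f$ on
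$\partial^+S_j$.

Because $x_{j+1}\notin S_j$, the center $c_{j+1}$ differs from all earlier
ones. It lies within distance $\ell+1+\delta\ell\le(1+2\delta)\ell$ of one
of them. Thus the procedure stops, the set $\{c_1,\dots,c_k\}$ is
connected, and
\[
 k\ge\frac{\dist(x,y)}{(1+2\delta)\ell}\ge\frac\Theta2\ge\frac1\delta .
\]

Let $j<k$. By Lemma~\ref{lem:max}, $f\ge f(x_{j+1})-C\Theta$ on
$S_j\cup\partial^+S_j$. This set contains $x_j$ and
$\partial^+B_\ell(c_j)$. If $c_j$ is good, then \eqref{eq:gri} gives
$f(x_j)\ge m-C\Theta+\min_{\partial^+B_\ell(c_j)}f$. In both cases,
\[
 f(x_j)\ge f(x_{j+1})+m\,\mathbf 1_{\{c_j\text{ good}\}}-C\Theta .
\]
Sum over $j<k$, and use \eqref{eq:peierls} and $f(x_k)\ge-\Theta$. For
$C_1$ large we obtain
\[
 D(x,y)\ge\bigl((1-\delta)k-1\bigr)m-Ck\Theta\ge(1-3\delta)km .
\]
The lower bound on $k$ finishes the proof.
\end{proof}

\subsection{Insulating scales}
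For the rest of this section we use the norm $|\cdot|_\infty$, so that
$B_\ell=Q_\ell$. For integers $\ell$, define
\[
 \pi(\ell)=\Pp\{X(\ell,1/10)<\log^3\ell\},\qquad p_*=p(1/10).
\]
The next statement is a form of multiscale analysis that starts from a
fixed failure probability, as in \cite{GK01}.

\begin{proposition}\label{prop:msa}
There is a constant $\ell_*$ such that, if $\pi(\ell_0)\le p_*$ for some
$\ell_0\ge\ell_*$, then
\[
 \Pp\{X(n,1/10)<n/\ell_0\}\le Ce^{-c\log^2n}
 \qquad\text{for all }n\ge\ell_0^2 .
\]
\end{proposition}

\begin{proof}
Put $\ell_k=\ell_0^{2^k}$, $\delta_0=1/10$, and
$\delta_k=(\log\ell_k)^{-1/(d+2)}$ for $k\ge1$. Take $\ell_*$ so large
that $\delta_k\le1/10$. Define
\[
 \mu_0=\frac{\log^3\ell_0}{\ell_0},\qquad
 \mu_{k+1}=(1-6\delta_k)(1-\delta_{k+1})\mu_k .
\]
The $\delta_k$ decay geometrically for $k\ge1$, so $\mu_k\ge c\mu_0$.
Consequently $\mu_k\ell_k\ge c\log^3\ell_k$. We show by induction that
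\begin{equation}\label{eq:ind}
 \Pp\{X(\ell_k,\delta_k)<\mu_k\ell_k\}\le p(\delta_k).
\end{equation}
For $k=0$ this is the hypothesis.

Assume \eqref{eq:ind}, and let $\ell_k^2\le n\le\ell_k^4$. Apply
Lemma~\ref{lem:lift} on $\Z_{4n}^d$ with $\ell=\ell_k$, $\delta=\delta_k$,
$m=\mu_k\ell_k$ and $\Theta=\log^2n$. Its conditions hold for large
$\ell_*$, because $\Theta\le16\log^2\ell_k$ and
$\delta m\ge c(\log\ell_k)^{11/4}$. Combining it with
Lemma~\ref{lem:exit}, we get for every $\delta'\le1/10$
\[
 \Pp\{X(n,\delta')<(1-6\delta_k)(1-\delta')\mu_kn\}\le Ce^{-c\log^2n}.
\]
The choice $n=\ell_{k+1}$, $\delta'=\delta_{k+1}$ proves \eqref{eq:ind}
for $k+1$, since $p(\delta_{k+1})=\ell_{k+1}^{-C_1}$. The choice
$\delta'=1/10$ proves the proposition, since $c\mu_0\ge1/\ell_0$ for large
$\ell_*$.
\end{proof}

We take $\ell_*$ large enough for the estimates below, and define the
\emph{finite-size scale}
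\[
 \ell_c=\inf\{\ell\ge\ell_*:\pi(\ell)\le p_*/2\}\in[\ell_*,\infty].
\]

\part{The slow alternative}

\section{Costs below the finite-size scale}\label{sec:slow}

Below $\ell_c$, a box is cheap to leave with probability at least
$p_*/2$. We first raise this probability, and then assemble the cheap
crossings into a connection between any two sites.

\subsection{Disjoint witnesses}

\begin{lemma}[Amplification]\label{lem:bkr}
Let $\Gamma$ be finite and connected, let $S,T\subset\Gamma$ be nonempty
and disjoint, and let $m\ge0$. Let $\mathcal R$ be the event of
$\Theta$-regularity. Suppose that $\Pp\{D(S,T)\le m\}\ge q>0$ and
$\Pp(\mathcal R^c)\le q/2$. Then
\[
 \Pp\{D(S,T)>Cq^{-1}\Theta(m+\Theta)\}
 \le e^{-\Theta/2}+\Pp(\mathcal R^c).
\]
\end{lemma}

\begin{proof}
Let $\mathcal A=\{D(S,T)>m\}\cup\mathcal R^c$, so that
$\Pp(\mathcal A)\le1-q/2$. Put $m'=m+(C_0+2)\Theta$ and
$k=\lceil\Theta/q\rceil$. Suppose that $V\in\mathcal R$ and
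$D(S,T)>(k+1)m'$. Write $f=D(S,\cdot)$, and for $1\le j\le k$ define
\[
 S_j=\{f\le jm'\},\qquad T_j=\{f>(j+1)m'\},\qquad
 J_j=\Gamma\setminus(S_j\cup T_j).
\]
Then $S\subset S_j$ and $T\subset T_j$, and the sets $J_j$ are pairwise
disjoint. For $a\in S_j$ and $b\in T_j$ we have
$f(b)\le f(a)+D(a,b)+\Theta$. Hence $D(S_j,T_j)\ge m'-\Theta$.

Let $V'$ agree with $V$ on $J_j$, and let $D'$ be its cost function. If
$V'\notin\mathcal R$, then $V'\in\mathcal A$. If $V'\in\mathcal R$, then
Lemma~\ref{lem:surgery} gives
\[
 D'(S,T)\ge D'(S_j,T_j)\ge m'-\Theta-C_0\Theta>m,
\]
so again $V'\in\mathcal A$. Thus $J_1,\dots,J_k$ are disjoint witnesses of
$\mathcal A$. By (I3), this happens with probability at most
$(1-q/2)^k\le e^{-\Theta/2}$.
\end{proof}

\subsection{The cubic torus}

\begin{proposition}\label{prop:slow}
Let $\eps>0$, let $1\le R<\ell_c$ be an integer, and let $L\ge10R$.
W.o.p.\ at scale $L$,
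\[
 D_{\Z_L^d}(x,y)\le C_\eps R^\eps\log^5L
\]
for all $x,y$ at sup-distance at most $R$.
\end{proposition}

\begin{proof}
Choose $\lambda\ge20$ such that $3^{-\eps}+24d\lambda^{-\eps}<1$. We may
assume that $L$ is large. Put $\Theta=\log^2L$, and let $\phi(s)$ be the
maximum of $D(x,y)_+$ over pairs at sup-distance at most $s$.

Fix an integer $\ell$ with $\max(\ell_*,20)\le\ell\le R$, and put
$r=\lceil\ell/\lambda\rceil\le\ell/10$. Since $\pi(\ell)>p_*/2$,
Lemma~\ref{lem:exit} gives, on the torus,
\[
 \Pp\{D(Q_{\ell/10},\partial Q_\ell)\le2\log^3L\}\ge p_*/4 .
\]
Cover $Q_{\ell/10}$ and $\partial Q_\ell$ by at most $C\lambda^d$
translates of $Q_r$. By the pigeonhole principle and translation
invariance, there is a deterministic $w\in\Z^d$ such that
$\ell/2\le|w|_\infty\le3\ell/2$ and
\[
 \Pp\{D(Q_r,Q_r(w))\le2\log^3L\}\ge c\lambda^{-2d}.
\]
Lemma~\ref{lem:bkr} shows that, w.o.p.,
$D(Q_r,Q_r(w))\le M:=C_\lambda\log^5L$.

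The same bound holds for all translates, and for every $w'$ obtained from
$w$ by permutations and sign changes of the coordinates. Take the union
bound over these choices and over $\ell$, and assume regularity. Then, for
all $x$ and all such $w'$,
\[
 D(x,x+w')\le2\phi(r)+M+2\Theta .
\]

Put $b=2|w|_\infty\in[\ell,3\ell]$. Each vector $\pm be_i$ is the sum of
two of the vectors $w'$: move the largest coordinate of $w$ to position
$i$, and give the other coordinates opposite signs in the two summands.
Thus every $z\in Q_{6\ell}$ is a sum of at most $12d$ vectors $w'$ and one
vector of sup-norm at most $b/2$. It follows that
\[
 \phi(6\ell)\le\phi(3\ell/2)+12d\bigl(2\phi(r)+M+3\Theta\bigr).
\]
Taking $\ell=\lceil s/6\rceil$, we find a constant $s_0\ge\lambda$,
depending on $\eps$, such that
\[
 \phi(s)\le\phi(s/3)+24d\,\phi(s/\lambda)+C_\eps\log^5L,
 \qquad s_0\le s\le R .
\]
For $s\le s_0$, \eqref{eq:path} gives $\phi(s)\le C_\eps\Theta$. By the
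choice of $\lambda$, induction yields $\phi(s)\le C'_\eps s^\eps\log^5L$
for $1\le s\le R$.
\end{proof}

\subsection{From the cubic torus to the bar}

\begin{proposition}\label{prop:slowbar}
If $\ell_c=\infty$, then both estimates in Theorem~\ref{thm:bar}(ii)
hold.
\end{proposition}

\begin{proof}
Take $R=\lfloor L/10\rfloor$ in Proposition~\ref{prop:slow}. Any two sites
of $\Z_L^d$ are joined by boundedly many steps of sup-length at most $R$.
Since $\eps$ is arbitrary, this proves the bound on $G_{\Z_L^d}$.

Now let $L=W$, and let $B$ be the union of the slices $|t|\le R$. This
graph is a subset of both $\Z_W^d$ and $\Gamma_W$, and in both cases
$\partial B$ consists of the slices $\pm R$. On $\Z_W^d$ we have
$D(0,\partial B)\le W^\eps$ w.o.p. Two applications of
Lemma~\ref{lem:exit} give $D(0,\partial B)\le2W^\eps$ w.o.p.\ on
$\Gamma_W$.

By reflection symmetry, the cost on $\Gamma_W$ from $0$ to slice $R$ is at
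most $2W^\eps$ with probability at least $1/3$. By Lemma~\ref{lem:bkr}, it
is at most $W^{2\eps}$ w.o.p. A union bound shows that, w.o.p., every site
of $\Gamma_W$ has cost at most $W^{2\eps}$ to some site $R$ slices ahead.

Starting from slice $0$, make $\lfloor W^2/R\rfloor$ such moves, followed
by fewer than $R$ unit steps. By \eqref{eq:regular}, this gives
$\Delta_W\le CW^{1+2\eps}$ w.o.p. Proposition~\ref{prop:ring} yields
$\gamma_W=O(W^{-1+2\eps})$.
\end{proof}

\part{The insulating alternative}

\section{The Lyapunov norm}\label{sec:norm}

Throughout this section we assume that $\pi(\ell_0)\le p_*$ for some
$\ell_0\ge\ell_*$.

\subsection{Infinite volume}

\begin{lemma}\label{lem:infinite}
The limit $G=\lim_nG_{Q_n}$ exists entrywise almost surely. Its law is
invariant under translations and lattice symmetries.
Lemmas~\ref{lem:reset} and~\ref{lem:exit} and the bounds \eqref{eq:path}
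hold for it. Moreover:
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.2em]
\item If $|x|_\infty>\ell_0^2$, then
$D_{\Z^d}(0,x)\ge|x|_\infty/(3\ell_0)$ w.o.p.\ at scale $|x|$.
\item Let $r\ge\ell_0^2$, and let $\Gamma$ be $\Z^d$ or a torus with all
sides at least $4r^2$. W.o.p.\ at scale $r$,
\[
 |D_\Gamma(0,x)-D_{Q_{r^2}}(0,x)|\le1\qquad\text{for all }x\in Q_r .
\]
\end{enumerate}
The constants do not depend on $\ell_0$.
\end{lemma}

\begin{proof}
Let $n\ge\ell_0^2$, so that $n/\ell_0\ge\sqrt n$. Let $\Gamma\supset Q_n$
be a finite subset of $\Z^d$ or a torus with sides at least $4n$. Fix
$x\in Q_{n/10}$ and $y\in\Gamma$. By \eqref{eq:gri},
Proposition~\ref{prop:msa} and Lemma~\ref{lem:reset}(a),
\begin{equation}\label{eq:cauchy}
 \Pp\bigl\{|G_\Gamma(x,y)-G_{Q_n}(x,y)|>e^{-n/(2\ell_0)}\bigr\}
 \le Ce^{-c\log^2n},
\end{equation}
uniformly in $\Gamma$. Taking $\Gamma=Q_{n+1}$ and using the
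Borel--Cantelli lemma gives the limit $G$. By \eqref{eq:cauchy}, every
other exhaustion by boxes has the same limit in probability, which proves
the invariance.

The events in Lemma~\ref{lem:reset} and \eqref{eq:cauchy} are given by
strict inequalities, so their bounds pass to the limit. Identity
\eqref{eq:gri} also passes to the limit. The proofs of \eqref{eq:path} and
Lemma~\ref{lem:exit} use nothing else.

For (a), apply \eqref{eq:cauchy} with $n=|x|_\infty-1$. For (b), apply it
with $n=r^2$. The error is then at most $\exp(-r^{3/2}/2)$, whereas
\eqref{eq:path} gives $|G_{Q_{r^2}}(0,x)|\ge\exp(-Cr\log^2r)$ w.o.p.
\end{proof}

Write $D=D_{\Z^d}$ and $g(x)=\E D(0,x)$. Lemma~\ref{lem:reset} and
\eqref{eq:path} give
\[
 g(x+y)\le g(x)+g(y)+C,\qquad|g(x)|\le C(1+|x|),\qquad g(-x)=g(x).
\]
By Fekete's lemma, $\beta(x)=\lim_kg(kx)/k$ exists, and
\begin{equation}\label{eq:fekete}
 \beta(x)\le g(x)+C .
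\end{equation}
The function $\beta$ is subadditive, homogeneous and Lipschitz, so it
extends to a seminorm on $\R^d$. Since $|g(x)-g(y)|\le C(1+|x-y|)$,
convergence along rational directions implies
\begin{equation}\label{eq:uniform}
 g(x)=\beta(x)+o(|x|).
\end{equation}
Lemma~\ref{lem:infinite}(a) and \eqref{eq:path} give
$\beta(x)\ge|x|_\infty/(3\ell_0)$. Thus $\beta$ is a norm. With
$\beta_0=\beta(e_1)$, the norm $\beta/\beta_0$ is admissible.

\subsection{The two halves of the shape theorem}\label{sec:shape}
In the rest of this section, constants may depend on $\rho$ and $E$.

\begin{proposition}[Upper bound on the cost]\label{prop:upper}
For every $\eps>0$, w.o.p.\ at scale $n$,
\[
 D(x,y)\le\beta(y-x)+\eps n\qquad\text{for all }x,y\in Q_n .
\]
\end{proposition}

\begin{proof}
By a union bound it suffices to treat one pair $x,y$, with uniform
constants. Put $r=\lfloor n^{1/4}\rfloor$, $k=\lceil2n/r\rceil$ and
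$\Theta=\log^2n$. Round the coordinates of $(y-x)/k$ toward zero to get
$z\in Q_r$. The points $x_j=x+jz$, $0\le j\le k$, lie in $Q_n$, and
$|y-x_k|_\infty\le k$. W.o.p., \eqref{eq:regular} holds at all sites of
$Q_n$. If $z=0$, this gives $D(x,y)\le Ck\Theta=o(n)$. Otherwise it gives
\[
 D(x,y)\le\sum_{j<k}D(x_j,x_{j+1})+Ck\Theta .
\]

Let $Z_j$ be $D_{Q_{r^2}(x_j)}(x_j,x_{j+1})$, clipped to the interval
$[-r\log^3n,r\log^3n]$. By Lemma~\ref{lem:infinite}(b) and
\eqref{eq:path}, we have $|Z_j-D(x_j,x_{j+1})|\le1$ w.o.p. The second
moment bound then gives $\E Z_j\le g(z)+2$ for large $n$.

Variables $Z_j$ in the same residue class modulo $2r^2+1$ depend on
disjoint boxes, so they are independent. Hoeffding's inequality in each
class shows that, w.o.p.,
\[
 \sum_{j<k}Z_j\le k\bigl(g(z)+2\bigr)+Cr^2\sqrt k\,\log^4n .
\]
The last term is $O(n^{7/8}\log^4n)$. By \eqref{eq:uniform},
$kg(z)\le k\beta(z)+o(kr)\le\beta(y-x)+o(n)$, uniformly in $x,y$.
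\end{proof}

\begin{proposition}[Lower bound on the cost]\label{prop:lower}
Fix $\eps>0$, and let $\Gamma$ be a torus whose sides lie between $n$ and
$4n^2$. Let $\dist$ be the distance induced by $\beta/\beta_0$. W.o.p.\ at
scale $n$,
\[
 D_\Gamma(x,y)\ge(1-\eps)\beta_0\dist(x,y)
 \qquad\text{whenever }\dist(x,y)\ge n .
\]
\end{proposition}

\begin{proof}
We first work on $\Z^d$. Proposition~\ref{prop:upper} and \eqref{eq:path}
give $\E(D(x,y)-\beta(y-x))_+=o(\ell)$, uniformly in $x,y\in Q_\ell$. By
\eqref{eq:fekete}, the mean of $D(x,y)-\beta(y-x)$ is at least $-C$.
Therefore
\[
 \E|D(x,y)-\beta(y-x)|=o(\ell)\qquad\text{uniformly in }x,y\in Q_\ell .
\]

Fix $\eta>0$ and an $\eta\ell$-net of $Q_\ell$ whose size is bounded as
$\ell\to\infty$. With probability tending to one,
$D(x',y')\ge\beta(y'-x')-\eta\ell$ for all pairs in the net. For general
$x,y$, take the nearest net points $x',y'$. W.o.p.,
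\[
 D(x,y)\ge D(x',y')-D(x',x)-D(y,y')-2\log^2\ell,
\]
and Proposition~\ref{prop:upper} bounds $D(x',x)$ and $D(y,y')$ by
$C\eta\ell$. Since $\eta$ is arbitrary,
\[
 \frac1\ell\max_{x,y\in Q_\ell}|D(x,y)-\beta(y-x)|\longrightarrow0
 \qquad\text{in probability}.
\]

Now take $\delta=\min(\eps/7,1/10)$, and form $X(\ell,\delta)$ with the
norm $\beta/\beta_0$. The distance from $B_{\delta\ell}$ to
$\partial B_\ell$ is at least $(1-\delta)\ell-1$. By
Lemma~\ref{lem:exit},
\[
 \Pp\{X(\ell,\delta)<(1-2\delta)\beta_0\ell\}\longrightarrow0 .
\]
For large $n$, apply Lemma~\ref{lem:lift} with
$\ell=\lfloor\sqrt n\rfloor$, $m=(1-2\delta)\beta_0\ell$ and
$\Theta=\log^2n$.
\end{proof}

\begin{corollary}\label{cor:both}
For every $\eps>0$, we have $|D(0,x)-\beta(x)|\le\eps|x|$ w.o.p.\ at scale
$|x|$. Moreover, $\gamma_W\to\beta_0$ as $W\to\infty$.
\end{corollary}

\begin{proof}
The upper bound on $D(0,x)$ is Proposition~\ref{prop:upper}. For the lower
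bound, put $n=|x|_\infty$ and apply Proposition~\ref{prop:lower} on
$\Z_{4n^2}^d$. By Lemma~\ref{lem:infinite}(b), the costs on this torus and
on $\Z^d$ differ by at most $2$ w.o.p.

On the ring $\Gamma_W$, Proposition~\ref{prop:lower} with $n=W$ gives
\[
 \Delta_W\ge(1-\eps)\beta_0(W^2-1)\qquad\text{w.o.p.}
\]
For the other direction, put $r=\lfloor W^{1/4}\rfloor$. By
Lemma~\ref{lem:infinite}(b) and Proposition~\ref{prop:upper}, w.o.p.\ at
scale $W$,
\[
 D_{\Gamma_W}(x,x+re_1)\le(\beta_0+\eps)r
 \qquad\text{for all }x\in\Gamma_W .
\]
Chaining these steps with \eqref{eq:regular} gives
$\Delta_W\le(\beta_0+2\eps)W^2$ w.o.p. Proposition~\ref{prop:ring} now
shows that $\gamma_W\to\beta_0$.
\end{proof}

\section{Completion of the proofs}

We first record a stability bound. The total variation distance between
two $k$-fold product laws is at most $\sqrt k$ times the $L^2$ distance
between the square roots of their one-site densities. In the notation of
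Theorem~\ref{thm:harris}, this gives
\begin{equation}\label{eq:tv}
 |\pi(\ell)-\pi'(\ell)|\le(2\ell+1)^{d/2}h .
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:bar} and~\ref{thm:shape}]
If $\ell_c=\infty$, Proposition~\ref{prop:slowbar} gives $\gamma_W\to0$
and the estimates in (ii). If $\pi(\ell_0)\le p_*$ for some
$\ell_0\ge\ell_*$, and in particular if $\ell_c<\infty$, then
Corollary~\ref{cor:both} gives $\gamma_W\to\beta_0>0$. Thus the limit
always exists, and
\begin{equation}\label{eq:equiv}
 \gamma(E)>0\iff\ell_c<\infty\iff
 \pi(\ell)\le p_*\ \text{ for some }\ell\ge\ell_* .
\end{equation}
Theorem~\ref{thm:shape} follows from Lemma~\ref{lem:infinite},
Corollary~\ref{cor:both} and the Borel--Cantelli lemma, with
$\beta_E=\beta$.

Translation is continuous in $L^2$. By \eqref{eq:tv}, the inequality
$\pi(\ell)\le p_*/2$ at one energy therefore implies $\pi(\ell)\le p_*$ at
all nearby energies. By \eqref{eq:equiv}, $\Sigma$ is open.

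If $E\in\Sigma$, Proposition~\ref{prop:msa} gives \eqref{eq:msa}.
Conversely, assume \eqref{eq:msa}. For each $x\in Q_{n/10}$, apply
\eqref{eq:gri} with $\Gamma=Q_n$ and $B=Q_{\lfloor n/2\rfloor}(x)$. A
union bound and Lemma~\ref{lem:reset}(a) show that $X(n,1/10)\ge\mu n/3$
w.o.p. Hence $\pi(n)\to0$, and $E\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
For fixed $E\in\Sigma$, almost surely, $G(\cdot,0)\in\ell^2$ and
$(H-E)G(\cdot,0)=\delta_0$. Hence $\int(t-E)^{-2}\,d\nu_0(t)<\infty$. By
Fubini's theorem and (I4), the spectral measure of $\delta_0$ is almost
surely pure point in $\Sigma$. The same holds at every site, which proves
the first claim.

The ratio $G_{Q_n}(x,0)/G_{Q_n}(0,0)$ does not depend on $V_0$, by Schur's
formula. Call its limit $\varphi_E(x)$ when it exists. For fixed
$E\in\Sigma$, Theorem~\ref{thm:shape} shows that, almost surely,
$\varphi_E$ exists and satisfies
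\begin{equation}\label{eq:phi}
 \varphi_E(0)=1,\qquad(H-E)\varphi_E=0\ \text{ off }0,\qquad
 \log|\varphi_E(x)|=-\beta_E(x)+o(|x|).
\end{equation}

Let $\widehat H$ be the restriction of $H$ to $\Z^d\setminus\{0\}$. Let
$Z$ be the set of $E\in\Sigma$ for which \eqref{eq:phi} fails or $E$ is an
eigenvalue of $\widehat H$. These conditions are jointly Borel in $(E,V)$
and do not involve $V_0$. By Fubini's theorem, $Z$ is almost surely
Lebesgue-null. By (I4), almost surely, the spectral measure of $\delta_0$
does not charge $Z$.

On this event, let $\psi$ be an eigenfunction with eigenvalue
$E\in\Sigma$ and $\psi(0)\ne0$. Then $E$ is an atom of that spectral
measure, so $E\notin Z$. The function $\psi-\psi(0)\varphi_E$ is square
summable, vanishes at $0$, and is annihilated by $\widehat H-E$. It is
therefore zero, and $\psi$ has the decay in \eqref{eq:phi}. Repeating the
argument at every site covers all eigenfunctions, because a shift of the
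origin changes $\beta_E$ by a bounded amount.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harris}]
All constants in this proof are uniform, as nothing from
Subsection~\ref{sec:shape} is used except the identity
$\gamma(E)=\beta_0$. We may assume $\gamma(E)>0$, so that
$\ell_0:=\ell_c$ is finite. Since $\gamma'(E')=0$, \eqref{eq:equiv} gives
$\pi'(\ell_0)>p_*$, while $\pi(\ell_0)\le p_*/2$. By \eqref{eq:tv},
\[
 \ell_0\ge ch^{-2/d}.
\]

Put $R=\ell_0-1$, $r=\ell_0^2$ and $L=4r^2$. By
Proposition~\ref{prop:slow}, for every $\eta\in(0,1)$, we have
$D_{\Z_L^d}(0,Re_1)\le C_\eta\ell_0^\eta$ w.o.p.\ at scale $\ell_0$.
Lemma~\ref{lem:infinite}(b) transfers this bound to $\Z^d$, and
\eqref{eq:path} then gives $g(Re_1)\le C_\eta\ell_0^\eta$. By
\eqref{eq:fekete},
\[
 \gamma(E)=\frac{\beta(Re_1)}R\le C_\eta\ell_0^{-1+\eta}
 \le C_\eta h^{2(1-\eta)/d}.
\]
Take $\eta=d\eps/2$.
\end{proof}

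\section{Remaining technical proofs}\label{sec:technical}

\begin{proof}[Proof of Lemma~\ref{lem:corner}]
Put $\sigma=\|G_n(1,n)\|$ and $\kappa=1+\|G_n\|$. A solution of
$(H-E)\psi=0$ on slices $1,\dots,n$ is determined by
$v=(\psi_1,\psi_0)$, and $\Pi_nv=(\psi_{n+1},\psi_n)$. It is also
determined by the pair $(\psi_0,\psi_{n+1})$, through
\[
 \psi_t=-G_n(t,1)\psi_0-G_n(t,n)\psi_{n+1},\qquad1\le t\le n .
\]
On the $N$-dimensional space of solutions with $\psi_0=0$, we have
$\|v\|\le\sigma\|\Pi_nv\|$. Hence $s_N(\Pi_n)\ge1/\sigma$.

Next choose a unit vector $a$ with $\|G_n(1,n)a\|=\sigma$. Consider the
$(N+1)$-dimensional space of solutions with $\psi_{n+1}=\theta a$,
$\theta\in\R$. On this space,
\[
 \|\Pi_nv\|\le\kappa(\|\psi_0\|+|\theta|),\qquad
 |\theta|\sigma\le\kappa\|v\| .
\]
Since $\sigma\le\kappa$, the min-max principle gives
$s_N(\Pi_n)\le2\kappa^2/\sigma$. By (I1), $\E\log\kappa\le C\log(2nN)$.
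Therefore $|\E\log s_N(\Pi_n)-a_n|\le C\log(2nN)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{eq:peierls}]
The graph of centers has maximal degree at most $b=(C/\delta)^d$. So at
most $|\Gamma|(eb)^k$ connected sets have $k$ elements. A set with more
than $\delta k$ bad centers contains at least $\delta k/(b+1)$ bad centers
that are pairwise nonadjacent. Their balls are disjoint, so the events
that they are bad are independent. The probability that
\eqref{eq:peierls} fails for a given $k$ is thus at most
\[
 |\Gamma|\,(2eb)^k\,p(\delta)^{\delta k/(b+1)}\le|\Gamma|e^{-k},
\]
provided that $C_1$ is large. Summing over $k\ge\Theta/2$ completes the
proof.
\end{proof}

\end{document}
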